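\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\pt}{\mathbin{\widehat\otimes}}

\begin{document}
\title[A uniform algebra with the similarity property]{Cubic transfer function realizations and a proper uniform algebra with the similarity property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a polynomially convex compact set $X\subset\C^2$, with $P(X)\neq C(X)$, such that every bounded homomorphism $\Phi:P(X)\to B(H)$ satisfies $\|\Phi\|_{cb}\leq 18\|\Phi\|^3$. This gives a negative answer to Pisier's question whether the similarity property fails for every proper uniform algebra. Up to a constant, the matrix supremum norms over $X$ are described by transfer function realizations of degree three in scalar test functions. The main ingredient is a matrix-valued Schur-Agler cubic whose linearization has a right inverse of norm less than $2$, for every matrix size.
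\end{abstract}
\maketitle

\section{Introduction}

Let $X\subset\C^m$ be compact, write $\|\cdot\|_X$ for the supremum norm over $X$, and let $P(X)$ be the closure of the polynomials in $C(X)$. Suppose a commuting $m$-tuple $T$ of Hilbert space operators satisfies
\begin{equation}\label{E:vn}
\|q(T)\|\leq c\,\|q\|_X
\end{equation}
for all \emph{scalar} polynomials $q$. Does it satisfy such an inequality for \emph{matrix} polynomials, with a constant independent of their size? By theorems of Arveson \cite{arv} and Paulsen \cite[Chapter 9]{paulsen}, it does exactly when $T$ is similar to a tuple having a normal dilation with spectrum in $X$.

If the answer is yes for all $T$ and $c$, then $P(X)$ is said to have the \emph{similarity property}. For a general uniform algebra $\mathcal A\subset C(X)$ this means that all bounded homomorphisms $\Phi:\mathcal A\to B(H)$ are completely bounded. We call $\mathcal A$ \emph{proper} if $\mathcal A\neq C(X)$. Three cases give the background.

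1) The algebra $C(X)$ has the similarity property, and $\|\Phi\|_{cb}\leq\|\Phi\|^2$ for unital $\Phi$ \cite[Chapter 9]{paulsen}.

2) For $c=1$ the question is one about realization formulas. On the disk and bidisk every contractive matrix polynomial is a transfer function in the coordinates, so (\ref{E:vn}) extends to matrices with the same constant. That conclusion fails on the tridisk \cite{parrott}, on all norm balls of dimension at least three (see \cite{mpv}), and on the tetrablock \cite{mr}. Jury \cite{jury} attached to each finite-dimensional operator space $E$ a universal commutative operator algebra $UC(E)$, whose matrix unit balls consist of transfer functions, and asked how these algebras compare with supremum norm algebras. His comparison includes Paulsen's algebra $MAXA(\mathcal A)$, whose matrix norms are determined by the contractive homomorphisms of $\mathcal A$.

3) For $c>1$ the question on the disk is Halmos's problem. Pisier \cite{pisier-halmos} solved it by constructing a polynomially bounded operator which is not completely polynomially bounded. Thus the disk algebra fails the similarity property, and so do the polydisk and ball algebras.
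\vskip.1in
Pisier went on to ask whether \emph{every} proper uniform algebra fails the similarity property \cite{pisier-icm,pisier-degree}. He showed that the property always entails an estimate $\|\Phi\|_{cb}\leq K\|\Phi\|^d$, where the least exponent $d$ is an integer, the \emph{similarity degree}. He also showed that $d\leq2$ is impossible for a proper uniform algebra. Kislyakov \cite{kis} extended Pisier's counterexample to certain martingale algebras built from a uniform algebra with a bounded point derivation. To our knowledge the general question has remained open.

We answer it in the negative, with an algebra generated by two functions.

\begin{thm}\label{T:main}
There is a polynomially convex compact set $X\subset\overline{\D}^2$, with $P(X)\neq C(X)$, such that the following hold for every $n$ and every $M_n$-valued polynomial $p$ with $\|p\|_X\leq1$.
\begin{itemize}
\item[{\bf 1)}] {\textbf{\emph{Factorization.}}} There are diagonal matrices of polynomials $D_1,D_2,D_3$ with $\|D_i\|_X\leq 1$, and constant rectangular matrices $\alpha_0,\dots,\alpha_3$ with $\prod\|\alpha_i\|\leq18$, such that
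\begin{equation}\label{E:factor}
p=\alpha_0D_1\alpha_1D_2\alpha_2D_3\alpha_3 .
\end{equation}
\item[{\bf 2)}] {\textbf{\emph{Transfer function realization.}}} There are a diagonal matrix of polynomials $Q$ with $\|Q\|_X\leq1$ and a contractive matrix $\left(\begin{smallmatrix}A&B\\ C&0\end{smallmatrix}\right)$ such that $(QA)^3=0$ and
\[
p(z)=18\,C(I-Q(z)A)^{-1}Q(z)B .
\]
\item[{\bf 3)}] {\textbf{\emph{von Neumann inequality.}}} If a commuting pair $T$ satisfies (\ref{E:vn}) for scalar polynomials, then $\|p(T)\|\leq 18c^3$.
\end{itemize}
Moreover, every bounded homomorphism $\Phi:P(X)\to B(H)$ satisfies $\|\Phi\|_{cb}\leq18\|\Phi\|^3$.
\end{thm}

The algebra $P(X)$ is proper because it has a nontrivial Gleason part. By Pisier's lower bound its similarity degree is exactly $3$. The number of variables is also the least possible (Section~\ref{S:further}).

The proof starts in the algebra $UC(MAX(\ell^1_d))$ of \cite{jury}, whose unit ball is the Schur-Agler class of $\D^d$. In Section~\ref{S:cubic} we find an $M_n$-valued cubic $\Theta$ of Schur-Agler norm at most $7/2$. It comes with probability measures $\mu_u$ on $\D^d$, indexed by the unit ball of $M_n$, such that $\int\Theta\,d\mu_u=u$ and all holomorphic moments of $\mu_u$ are holomorphic in $u$. So every contractive matrix polynomial has a cubic realization on average. In Section~\ref{S:main} the law of large numbers turns this into a pointwise approximation on a domain of high dimension, without separating two given points into different Gleason parts. We then return to $\C^2$ and iterate.

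Several ideas are borrowed. Factorizations like (\ref{E:factor}) go back to Blecher and Paulsen \cite{bp}, and their relation to the similarity degree is due to Pisier \cite{pisier-degree}. Adjoining functions repeatedly while keeping an averaging operator is Cole's method \cite{cole}; for a doubly generated version of it see Izzo \cite{izzo}. Cole averages over finite branched covers, and the averaging used here is of a different kind. The map $R$ of Section~\ref{S:cubic} was suggested by the use of Fourier transforms and diagonal phases in quantum algorithms \cite{bv,inn}. It is also related to the complemented Hilbert spaces in $c_0\pt c_0$ found in \cite{cpv}.

\section{Preliminaries}\label{S:prelim}

\subsection{The factorization seminorm}
Let $K\subset\C^2$ be compact and $p$ an $M_n$-valued polynomial. Let $[p]_K$ be the infimum of $\prod\|\alpha_i\|$ over all polynomial identities (\ref{E:factor}) in which the $D_i$ are diagonal and $\|D_i\|_K\leq1$.

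This is a seminorm. To add two factorizations, scale them so that $\|\alpha_1\|=\|\alpha_2\|=1$ and $\|\alpha_0\|=\|\alpha_3\|$. Then put the two matrices $\alpha_0$ in a row, put the two matrices $\alpha_3$ in a column, and take direct sums of the other factors.

Shrinking $K$ does not increase $[p]_K$. For a constant matrix $\alpha$ and a scalar polynomial $q$ we have $[q\alpha]_K\leq\|q\|_K\|\alpha\|$. Summing over the entries of $p$ gives
\begin{equation}\label{E:crude}
[p]_K\leq n^2\|p\|_K .
\end{equation}

\subsection{The Gleason distance}
For points $a,b$ of a bounded open set $\Omega\subset\C^m$, not necessarily connected, put
\[
\rho_\Omega(a,b)=\sup\{|g(a)-g(b)| : g \text{ holomorphic on }\Omega,\ |g|\leq 1\}.
\]
For a compact set $K$ define $\rho_K(a,b)$ in the same way, using polynomials with $\|g\|_K\leq1$. If $a\neq b$ and $\rho_K(a,b)<2$, then $P(K)\neq C(K)$.

We use two classical theorems \cite{gr}. The \emph{Oka-Weil theorem} says that a function holomorphic near a polynomially convex compact set $K$ is a uniform limit of polynomials on $K$. In particular $\rho_\Omega\leq\rho_K$ for every bounded open $\Omega$ containing such a $K$. \emph{Cartan's extension theorem} says that a holomorphic function on a closed analytic subvariety of a pseudoconvex open set extends holomorphically to that open set.

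\subsection{Tensor norms}
For finite sets $I_i$, we identify the projective tensor product of the spaces $\ell^\infty(I_i)$ with the functions on $\prod I_i$, and write $\|\cdot\|_\wedge$ for its norm. Its open unit ball is the convex hull of the elementary tensors whose factors all have norm less than $1$.

Grothendieck's inequality says that if $\xi_i,\xi'_j$ are finitely many vectors in $\ell^2$, and $\langle\cdot,\cdot\rangle$ is the bilinear pairing, then
\begin{equation}\label{E:groth}
\big\|(\langle\xi_i,\xi'_j\rangle)_{i,j}\big\|_\wedge\leq K_G\max_i\|\xi_i\|\max_j\|\xi'_j\| .
\end{equation}
For complex scalars $K_G<1.405$ \cite{haagerup}.

\section{Cubic realizations}\label{S:cubic}

\subsection{A linear right inverse}

\begin{thm}\label{T:cubic}
For each $n$ there are finite sets $I_1,I_2,I_3$ and contractive matrices $\alpha_0,\dots,\alpha_3$ such that the linear map
\begin{gather*}
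\theta:\ell^\infty(I_1)\pt\ell^\infty(I_2)\pt\ell^\infty(I_3)\to M_n,\\
\theta(y'\otimes y''\otimes y''')=\alpha_0\diag(y')\alpha_1\diag(y'')\alpha_2\diag(y''')\alpha_3,
\end{gather*}
has a complex linear right inverse $\Lambda$ with $\|\Lambda\|\leq 8/5$.
\end{thm}

\begin{proof}
Fix $0<\varepsilon<1$. Let $\gamma$ be a standard complex Gaussian column vector in $\C^n$, so $\E\gamma\gamma^*=I$. Partition $\C^n$ into Borel sets $E_j$, $j\in\Z_k$, with $p_j=\mathbb P(\gamma\in E_j)>0$, and put
\[
m_j=\E[\gamma\mid\gamma\in E_j],\qquad \Sigma=\sum_j p_jm_jm_j^*.
\]
Then $\Sigma\leq I$. We take the partition fine enough that $\Sigma\geq(1-\varepsilon)I$.

Let $N\geq2n$ be large. Implied constants below depend only on $n$ and the partition. Put $\zeta=e^{2\pi i/N}$ and $\eta=e^{2\pi i/k}$. For $t\in\Z_N$ let $w_t$ be the column with entries $\zeta^t,\zeta^{2t},\dots,\zeta^{nt}$, so that $\sum_tw_tw_t^*=NI$. The indices are
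\[
t\in I_1=\Z_N,\qquad (s,l)\in I_2=\Z_N\times\Z_k,\qquad (r,j)\in I_3=\Z_N\times\Z_k.
\]
Let column $t$ of $\alpha_0$ be $N^{-1/2}w_t$, let row $(r,j)$ of $\alpha_3$ be $(p_j/N)^{1/2}m_j^*$, and set
\[
\alpha_1(t;s,l)=\frac{\zeta^{st}}{\sqrt{Nk}},\qquad \alpha_2(s,l;r,j)=\frac{\zeta^{rs}\eta^{lj}}{\sqrt{Nk}}.
\]
Then $\alpha_0$ and $\alpha_1$ are coisometries, $\alpha_2$ is unitary, and $\alpha_3^*\alpha_3=\Sigma$. For $u\in M_n$ define
\[
(\Lambda_0u)(t;s,l;r,j)=\frac{\sqrt{p_j}}{N}\,\zeta^{-st-rs}\eta^{-lj}\,w_t^*um_j .
\]
In $\theta(\Lambda_0u)$ the phases $\zeta^{st+rs}\eta^{lj}$ cancel. Summing over $s,l,r$ leaves
\[
\theta(\Lambda_0u)=\frac1N\sum_{t,j}p_j\,w_tw_t^*\,u\,m_jm_j^*=u\Sigma .
\]
So $\Lambda u=\Lambda_0(u\Sigma^{-1})$ is a right inverse of $\theta$. With $\kappa=\sqrt\pi/2$, we will show that
\begin{equation}\label{E:goal}
\|\Lambda_0u\|_\wedge\leq K_G/\kappa+O(N^{-1/2})
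\end{equation}
for every unitary $u$. The unit ball of $M_n$ is the convex hull of the unitaries, and $K_G/\kappa<1.59$. Hence (\ref{E:goal}) proves the theorem, on taking $\varepsilon$ small and then $N$ large.

For a function $f$ on $\Z_N\times\Z_k$ define $Rf\in\ell^\infty(I_2)\pt\ell^\infty(I_3)$ by
\[
(Rf)(s,l;r,j)=(Np_j)^{-1/2}\zeta^{-rs}\eta^{-lj}f(s,j).
\]
If $e_t$ are the unit vectors of $\ell^\infty(I_1)$, then
\[
\Lambda_0u=\sum_te_t\otimes Rf_t,\qquad f_t(s,j)=N^{-1/2}\zeta^{-st}p_j\,w_t^*um_j .
\]

Let $h_t$, $t\in\Z_N$, be independent standard complex Gaussians, and put
\[
\omega_t=h_t/|h_t|,\qquad \gamma_s=N^{-1/2}\sum_t\zeta^{st}h_tw_t .
\]
The variables $g_s=N^{-1/2}\sum_t\zeta^{st}h_t$ are again independent standard Gaussians, and $\gamma_s$ has entries $g_{s+1},\dots,g_{s+n}$. So each $\gamma_s$ is distributed like $\gamma$, and is independent of $\gamma_{s'}$ for all but $2n-1$ values of $s'$. Fix a unitary $u$, and let $F(s,j)$ be the indicator of the event $u^*\gamma_s\in E_j$. We need three estimates.

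\emph{Claim 1:} For every $f$,
\[
\|Rf\|_\wedge\leq K_G\Big(\max_s\sum_j|f(s,j)|\Big)^{1/2}\Big(\max_j\frac1{Np_j}\sum_s|f(s,j)|\Big)^{1/2}.
\]
In particular $\|Rf\|_\wedge=O(\max|f|)$.

\emph{Claim 2:} $\E\|RF\|_\wedge\leq K_G+O(N^{-1/2})$.

\emph{Claim 3:} $\E[\omega_tF(s,j)]=\kappa f_t(s,j)+O(N^{-3/2})$, uniformly in $t,s,j$.

Granting these, let $\omega=(\omega_t)$, a random unit vector of $\ell^\infty(I_1)$. Then
\[
\kappa\Lambda_0u=\E[\omega\otimes RF]+\sum_te_t\otimes R\big(\kappa f_t-\E[\omega_tF]\big).
\]
Claim 2 bounds the first term. By Claims 1 and 3, each of the other $N$ terms has norm $O(N^{-3/2})$. This gives (\ref{E:goal}).

\emph{Proof of Claim 1:} Write $f=f'f''$ with $|f'|=|f''|=|f|^{1/2}$. In $\ell^2(\Z_N\times\Z_k)$, with standard basis $e_{s,j}$, put
\[
\xi_{s,l}=\sum_j\eta^{-lj}f'(s,j)e_{s,j},\qquad \xi'_{r,j}=(Np_j)^{-1/2}\sum_s\zeta^{-rs}f''(s,j)e_{s,j}.
\]
The supports of these vectors can meet only at $(s,j)$. Thus $\langle\xi_{s,l},\xi'_{r,j}\rangle=(Rf)(s,l;r,j)$, and (\ref{E:groth}) applies.

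\emph{Proof of Claim 2:} We have $\sum_jF(s,j)=1$. Since $u^*\gamma_s$ is distributed like $\gamma$, the variable $Y_j=(Np_j)^{-1}\sum_sF(s,j)$ has mean $1$. By the independence noted above, its variance is at most $2n/(Np_j^2)$. Therefore
\[
\E\max_jY_j^{1/2}\leq1+\sum_j\E|Y_j-1|=1+O(N^{-1/2}),
\]
and Claim 1 applies.

\emph{Proof of Claim 3:} We have $\E[h_t\gamma_s^*]=N^{-1/2}\zeta^{-st}w_t^*$. So we can write $h_t=v+\sigma h$, where
\[
v=N^{-1/2}\zeta^{-st}w_t^*\gamma_s,\qquad \sigma=(1-n/N)^{1/2},
\]
and $h$ is a standard complex Gaussian independent of $\gamma_s$. Thus $\E[\omega_t\mid\gamma_s]=\psi(v/\sigma)$, where
\[
\psi(w)=\frac1\pi\int_\C\frac z{|z|}\,e^{-|z-w|^2}\,dA(z).
\]
The function $\psi$ is smooth, odd and bounded. Its linear part at $0$ is
\[
\frac1\pi\int_\C\frac z{|z|}(\bar zw+z\bar w)e^{-|z|^2}\,dA(z)=\kappa w .
\]
Hence $\psi(w)-\kappa w=O(|w|^3)$ on all of $\C$, and so
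\[
\E[\omega_t\mid\gamma_s]=\kappa v+O(|v|/N+|v|^3).
\]
Since $v$ is Gaussian with variance $n/N$, the error has $L^1$ norm $O(N^{-3/2})$. Finally, $F(s,j)$ is a function of $\gamma_s$, and
\[
\E[vF(s,j)]=N^{-1/2}\zeta^{-st}w_t^*u\,\E[u^*\gamma_sF(s,j)]=f_t(s,j).\qedhere
\]
\end{proof}

\subsection{Measures with holomorphic moments}
Let $\mathcal B$ denote the open unit ball of $M_n$. Put $d=|I_1|+|I_2|+|I_3|$, and for $y=(y',y'',y''')\in\C^d$ define
\[
\Theta(y)=\tfrac72\,\theta(y'\otimes y''\otimes y''').
\]
Then $\Theta(0)=0$ and $\|\Theta\|\leq7/2$ on $\D^d$. Also, for a polynomial map $q:\C^2\to\C^d$,
\begin{equation}\label{E:theta}
[\Theta\circ q]_K\leq 7/2\quad\text{whenever } q(K)\subset\D^d .
\end{equation}

\begin{cor}\label{C:measures}
There are compactly supported probability measures $\nu_1,\dots,\nu_J$ on $\D^d$, and smooth functions $\lambda_j\geq0$ on $\mathcal B$ with sum $1$, such that the measures $\mu_u=\sum_j\lambda_j(u)\nu_j$ have the following properties.
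\begin{enumerate}
\item For each holomorphic $g$ on $\D^d$, the function $u\mapsto\int g\,d\mu_u-g(0)$ is the restriction to $\mathcal B$ of a complex linear functional.
\item $\int\Theta\,d\mu_u=u$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose $u_1,\dots,u_J\in M_n$ of norm at most $1.05$ whose convex hull contains $\mathcal B$. Each point of $\mathcal B$ is interior to the hull, so it is a convex combination of the $u_j$ with strictly positive weights. Near that point the weights can be chosen to be real affine functions. A partition of unity now gives smooth $\lambda_j\geq0$ with $\sum\lambda_j(u)=1$ and $\sum\lambda_j(u)u_j=u$.

For $g$ holomorphic on $\D^d$, let $g_{111}$ be the part of its Taylor series which is trilinear in $y',y'',y'''$. We regard it as a linear functional on the tensor product. For $y\in\D^d$, consider the probability measure on $\mathbb T^3$ with density $1+\operatorname{Re}(\tau_1\tau_2\tau_3)$, and take its image under $\tau\mapsto(\tau_1y',\tau_2y'',\tau_3y''')$. The integral of $g$ against this image is
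\[
g(0)+\tfrac12\,g_{111}(y'\otimes y''\otimes y''').
\]
The tensor $\frac47\Lambda u_j$ has norm at most $0.96$. It is therefore a convex combination of tensors $y'\otimes y''\otimes y'''$ with $y\in\D^d$. Let $\nu_j$ be the same convex combination of the corresponding measures. Since $\Lambda$ is linear,
\[
\int g\,d\mu_u=g(0)+\tfrac27\,g_{111}(\Lambda u).
\]
Both assertions follow.
\end{proof}

\section{Main Theorem}\label{S:main}

The first two subsections provide the two halves of an inductive step, and the third carries out the induction.

\subsection{Adjoining a realization}
For $y=(y^1,\dots,y^M)\in(\C^d)^M$ put
\[
\Theta_M(y)=\frac1M\sum_{i=1}^M\Theta(y^i).
\]

\begin{prop}\label{P:adjoin}
Let $U\subset\C^2$ be bounded and open, let $a,b\in U$, and let $\delta>0$. Let $p$ be an $M_n$-valued polynomial with $p(U)\subset\mathcal B$ and $p(a)=p(b)=0$. Define
\[
\Omega_M=\{(z,y)\in U\times(\D^d)^M:\|\Theta_M(y)-p(z)\|<\delta\}.
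\]
Then
\[
\limsup_{M\to\infty}\rho_{\Omega_M}\big((a,0),(b,0)\big)\leq\rho_U(a,b).
\]
\end{prop}

\begin{proof}
Fix a smooth $\chi:M_n\to[0,1]$ which equals $1$ on $\{\|u\|\leq\delta/2\}$ and has compact support in $\{\|u\|<\delta\}$. Let $g_M$ be holomorphic on $\Omega_M$ with $|g_M|\leq1$, and put
\[
h_M(z,y)=\chi\big(\Theta_M(y)-p(z)\big)\,g_M(z,y).
\]
Extended by zero, $h_M$ is smooth on $U\times(\D^d)^M$ and bounded by $1$. It is holomorphic on the open set
\[
\Omega_M'=\{(z,y)\in\Omega_M:\|\Theta_M(y)-p(z)\|<\delta/2\}.
\]
The derivatives $\partial h_M/\partial\bar z_k$ fall only on the cutoff, so they are bounded independently of $M$. Define
\[
G_M(z)=\int h_M(z,y)\,d\mu_{p(z)}^{\otimes M}(y).
\]
This function is smooth on $U$ and bounded by $1$. We will show that it is nearly holomorphic.

Fix $z\in U$ and an index $j$. Suppose that the $y^i$, $i\neq j$, are independent, and that their laws $\sigma_i$ on $\D^d$ satisfy $\int\Theta\,d\sigma_i=p(z)$. Apply Hoeffding's inequality to the real and imaginary parts of each matrix entry. It shows that
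\begin{equation}\label{E:good}
\Big\|\frac1M\sum_{i\neq j}\big(\Theta(y^i)-p(z)\big)\Big\|<\frac\delta4
\end{equation}
outside an event of probability at most $\beta_M=C_1e^{-C_2M}$. Here $C_1,C_2>0$ depend only on $n$ and $\delta$.

The omitted term has norm at most $9/(2M)$, and we take $M$ so large that this is less than $\delta/4$. Then (\ref{E:good}) implies that $(z,y)\in\Omega_M'$ for \emph{every} $y^j\in\D^d$. In particular $h_M$ is then holomorphic in $y^j$ on the whole polydisk. So if $\tau$ is a compactly supported complex measure on $\D^d$ which annihilates holomorphic functions, integration in $y^j$ first gives
\begin{equation}\label{E:hybrid}
\Big|\int h_M(z,\cdot)\,d(\sigma_1\otimes\dots\otimes\tau\otimes\dots\otimes\sigma_M)\Big|\leq\beta_M\|\tau\|,
\end{equation}
where $\tau$ is in the $j$th place.

By the product rule, $\partial G_M/\partial\bar z_k$ is a sum of $M+1$ terms. One of them is the integral of $\partial h_M/\partial\bar z_k$. It is $O(\beta_M)$, since the integrand is bounded and vanishes on $\Omega'_M$. The others have the form (\ref{E:hybrid}), with
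\[
\sigma_i=\mu_{p(z)},\qquad \tau=\sum_l\frac{\partial(\lambda_l\circ p)}{\partial\bar z_k}(z)\,\nu_l .
\]
This $\tau$ annihilates every holomorphic $g$, because $\int g\,d\mu_{p(z)}$ is holomorphic in $z$ by Corollary~\ref{C:measures}. Its norm is locally bounded in $z$ and does not depend on $M$. Since $M\beta_M\to0$, we conclude that $\bar\partial G_M\to0$ locally uniformly on $U$.

Next, $\mu_0$ and the point mass $\delta_0$ give the same integral to every holomorphic function. In particular both give $\Theta$ the mean $0=p(a)$. Apply (\ref{E:hybrid}) at $z=a$ to each term of
\[
\mu_0^{\otimes M}-\delta_0^{\otimes M}=\sum_{j=1}^M\mu_0^{\otimes(j-1)}\otimes(\mu_0-\delta_0)\otimes\delta_0^{\otimes(M-j)}.
\]
This gives $|G_M(a)-g_M(a,0)|\leq2M\beta_M$. The same holds at $b$.

By the Cauchy-Pompeiu formula in each variable, the $G_M$ are locally equicontinuous. So every subsequence has a further subsequence converging locally uniformly on $U$. The limit is holomorphic and bounded by $1$. Hence $\limsup|g_M(a,0)-g_M(b,0)|\leq\rho_U(a,b)$ for every choice of the $g_M$.
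\end{proof}

\subsection{Returning to two variables}
Let $\pr:\C^m\to\C^2$ be the projection on the first two coordinates.

\begin{prop}\label{P:return}
Let $\Omega\subset\C^m$ be bounded and open, and let $\tilde a,\tilde b\in\Omega$ have distinct projections $a,b$. Suppose $\rho_\Omega(\tilde a,\tilde b)<c$, and let $\varepsilon>0$. Then there are a polynomially convex compact set $K\subset\C^2$ containing $a,b$ and a polynomial map $q:\C^2\to\C^m$ such that
\[
\rho_K(a,b)<c,\qquad q(K)\subset\Omega,\qquad |\pr q(z)-z|<\varepsilon\quad(z\in K).
\]
\end{prop}

\begin{proof}
We replace $\Omega$ by a fine net of complex lines, and embed most of the net in $\C^2$.

\emph{Step 1: the net.} For $h>0$ let $\Gamma=h(\Z+i\Z)$. A \emph{line of type $1$} is obtained by letting $z_1$ vary and fixing the other coordinates in $\Gamma$. For $2\leq j\leq m$, a \emph{line of type $j$} is obtained by letting $z_j$ vary, fixing $z_1$ in $\Gamma+(j-1)h/m$, and fixing the remaining coordinates in $\Gamma$. Let $V_h$ be the union of the finitely many such lines that meet $\Omega$. Two different lines can meet only if exactly one has type $1$. So no point lies on three lines. We call a point on two lines a \emph{node}.

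Let $a_h,b_h$ be points of $\Gamma^m$ nearest to $\tilde a,\tilde b$. For small $h$ they lie in $V_h\cap\Omega$. For a set $S\subset V_h$ containing them, let $\rho(S)$ be the supremum of $|g(a_h)-g(b_h)|$ over all $g:S\to\overline\D$ which, on each line $\ell$, are holomorphic in the relative interior of $S\cap\ell$. We claim that
\begin{equation}\label{E:net}
\rho(V_h\cap\Omega)<c\quad\text{for all small }h.
\end{equation}

If not, there are such functions $g_h$ on $V_h\cap\Omega$, along a sequence $h\to0$, with $|g_h(a_h)-g_h(b_h)|\geq c-h$. From any point of the net, a line of type $1$ can be reached by moving at most $h$ along the net. From a line of type $1$, a line of any other type can be reached in the same way. By changing one coordinate at a time, we can therefore join two nearby points $z,z'\in V_h$ in a compact subset of $\Omega$ by a path in $V_h$ of length $O(|z-z'|+h)$. Cauchy's estimates along the path give
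\[
|g_h(z)-g_h(z')|=O(|z-z'|+h).
\]
The Arzel\`a-Ascoli argument yields a subsequence and a continuous $g:\Omega\to\overline\D$ such that $g_h(z_h)\to g(z)$ whenever $z_h\in V_h$ and $z_h\to z\in\Omega$. Every closed coordinate disk in $\Omega$ is a limit of parallel disks in $V_h$. So $g$ is holomorphic in each variable, and hence holomorphic. But $|g(\tilde a)-g(\tilde b)|\geq c$, a contradiction. This proves (\ref{E:net}).

\emph{Step 2: removing crossings.} Fix a small $h$ and write $V=V_h$. Let $Z$ consist of the nodes together with $a_h,b_h$. A generic linear map $\C^m\to\C^2$ is injective on $Z$ and takes the lines of $V$ onto distinct lines. Choose one close to $\pr$, and compose it with an affine automorphism of $\C^2$ close to the identity. If $h$ is small enough, we obtain an affine map $\psi$ with the same two properties such that
\[
\psi(a_h)=a,\qquad\psi(b_h)=b,\qquad|\psi-\pr|<\varepsilon/2\ \text{ on }\Omega .
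\]

Let $F$ be the set of points of $V\setminus Z$ which have the same image under $\psi$ as some other point of $V$. Then $F$ is finite and $\psi$ is injective on $V\setminus F$. As $F$ contains no nodes, Riemann's removable singularity theorem gives $\rho((V\cap\Omega)\setminus F)<c$. On each line, exhaust this set by the interiors of finite unions of closed disks. By Montel's theorem, some finite union $L\subset(V\cap\Omega)\setminus F$ of closed disks contains $a_h,b_h$ and has $\rho(L)<c$.

\emph{Step 3: polynomial convexity.} For each line $\ell$, choose a point outside $Z$ in each of the finitely many bounded components of $\ell\setminus L$. Let $\Pi$ be the set of all chosen points. Choose a relatively open $W\subset V$ containing $L$, whose closure is a compact subset of $(V\cap\Omega)\setminus(F\cup\Pi)$.

Take linear coordinates $(\xi,\xi')$ on $\C^2$ in which every $\psi(\ell)$ is the graph of an affine function $\xi'=s_\ell(\xi)$. We use $\xi$ as the coordinate on $\ell$. Let $r_\ell(\xi)$ be a rational function which vanishes on $Z\cap\ell$ and whose finite poles are exactly the points of $\Pi\cap\ell$. For small $t>0$ define
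\[
\varphi:V\setminus\Pi\to\C^2,\qquad \varphi=\big(\xi,\ s_\ell(\xi)+t\,r_\ell(\xi)\big)\ \text{ on }\ell .
\]
This is well defined at the nodes, since $\varphi=\psi$ on $Z$.

Take two different lines $\ell,\ell'$. Consider the compact set of values of $\xi$ which occur on both $\overline W\cap\ell$ and $\overline W\cap\ell'$. On this set the affine function $s_\ell-s_{\ell'}$ can vanish only at the node $\ell\cap\ell'$, where $r_\ell-r_{\ell'}$ vanishes too. So $|r_\ell-r_{\ell'}|$ is at most a constant times $|s_\ell-s_{\ell'}|$ there. It follows that $\varphi$ is injective on $\overline W$ for small $t$. We also take $t$ so small that the graphs $C_\ell=\varphi(\ell\setminus\Pi)$ are distinct, that they are transverse at the images of the nodes, and that $|\varphi-\pr|<\varepsilon$ on $L$.

Put $K=\varphi(L)$. Then $a,b\in K$, and composing polynomials with $\varphi$ shows that $\rho_K(a,b)\leq\rho(L)<c$.

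The polynomial hull $\widehat K$ lies in the algebraic curve $\bigcup C_\ell$. Suppose $z\notin K$ lies on $C_\ell$ and on no other graph. The restrictions of polynomials to $C_\ell$ form the algebra $\C[\xi,r_\ell]$, which consists of all rational functions with finite poles in $\Pi\cap\ell$. By Runge's theorem there is a polynomial $f$ with $f(z)=1$ and $|f|\leq1/2$ on $\varphi(L\cap\ell)$. There is also a polynomial $f_0$ with $f_0(z)=1$ which vanishes on the other graphs. Then $\|f_0f^j\|_K\to0$, so $z\notin\widehat K$.

Distinct graphs meet in finitely many points, so $\widehat K\setminus K$ is finite. A point of this set would be isolated in $\widehat K$. The Oka-Weil theorem would then give a polynomial close to $1$ at that point and close to $0$ on $K$, which is impossible. Thus $K=\widehat K$.

\emph{Step 4: the polynomial map.} Let $B_0=\varphi(\overline W\setminus W)$, a compact set disjoint from $K$. Then $\varphi(W)$ is a closed analytic curve in $\C^2\setminus B_0$, and its only singularities are transverse double points. The inverse of $\varphi|_W$ is holomorphic on this curve. Indeed, at a double point we may take the branches as coordinate axes, and holomorphic functions $f_1,f_2$ on the axes with $f_1(0)=f_2(0)$ have the common extension $f_1(z_1)+f_2(z_2)-f_1(0)$.

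Choose an open polynomial polyhedron containing $K$ and missing $B_0$. By Cartan's theorem the inverse extends holomorphically from the curve to this polyhedron. By the Oka-Weil theorem it is a uniform limit on $K$ of polynomial maps. It takes $K$ onto the compact set $L\subset\Omega$, on which $|\varphi-\pr|<\varepsilon$. So any sufficiently close polynomial approximation $q$ has the required properties.
\end{proof}

\subsection{Construction of $X$}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Put $a=(1/2,0)$ and $b=-a$. Consider the square matrix polynomials, of all sizes, which vanish at $a$ and $b$ and have coefficients in $\mathbb Q+i\mathbb Q$. List them in a sequence $p_1,p_2,\dots$ in which each occurs infinitely often.

We construct open sets $U_1\supset U_2\supset\cdots$ and polynomially convex compact sets $K_k\subset U_k$ containing $a,b$, such that
\begin{gather}
\rho_{K_k}(a,b)<3/2,\label{E:ind1}\\
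\|p_k\|_{\overline U_k}<1\quad\Longrightarrow\quad[p_k]_{\overline U_{k+1}}\leq 7/2+1/k.\label{E:ind2}
\end{gather}
Start with $U_1=\D^2$ and $K_1=\frac9{10}\overline\D^2$. The Schwarz lemma, applied to odd parts, gives $\rho_{K_1}(a,b)\leq10/9$.

Suppose $U_k$ and $K_k$ have been chosen. If $\|p_k\|_{\overline U_k}\geq1$, keep both sets. Otherwise let $n$ be the size of $p_k$, put $\delta=1/(2kn^2)$, and choose an open set $U\supset K_k$ with $\overline U\subset U_k$. Then $\rho_U(a,b)<3/2$. Proposition~\ref{P:adjoin}, applied to $p_k$, gives an $M$ with $\rho_{\Omega_M}((a,0),(b,0))<3/2$.

Apply Proposition~\ref{P:return} to $\Omega_M$ with $c=3/2$. We obtain a set $K_{k+1}$ satisfying (\ref{E:ind1}), and a polynomial map $q=(q',q'')$ into $\C^2\times(\C^d)^M$. For $z\in K_{k+1}$ we have $q'(z)\in U$, $|q'(z)-z|<\varepsilon$, and
\[
q''(z)\in(\D^d)^M,\qquad \|\Theta_M(q''(z))-p_k(q'(z))\|<\delta .
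\]
If $\varepsilon$ is small enough, it follows that $K_{k+1}\subset U_k$ and that on $K_{k+1}$
\begin{equation}\label{E:open}
q''\in(\D^d)^M,\qquad\|\Theta_M\circ q''-p_k\|<2\delta .
\end{equation}
Choose an open neighborhood $U_{k+1}\subset U_k$ of $K_{k+1}$ on whose closure (\ref{E:open}) still holds. By (\ref{E:theta}), (\ref{E:crude}) and the triangle inequality,
\[
[p_k]_{\overline U_{k+1}}\leq7/2+2\delta n^2 .
\]
This is (\ref{E:ind2}), and the induction is complete.

Let $X$ be the polynomial hull of $\bigcap_k\overline U_k$. Then $a,b\in X\subset\overline\D^2$, and $\|p\|_{\overline U_k}$ decreases to $\|p\|_X$ for every matrix polynomial $p$. By (\ref{E:ind1}), every scalar polynomial $g$ satisfies
\[
|g(a)-g(b)|\leq\tfrac32\lim_k\|g\|_{\overline U_k}=\tfrac32\|g\|_X .
\]
Hence $P(X)\neq C(X)$.

Suppose $p$ is in our list and $\|p\|_X<1$. Then $p=p_k$ and $\|p\|_{\overline U_k}<1$ for infinitely many $k$, so $[p]_X\leq7/2$ by (\ref{E:ind2}). Since $a,b$ are rational, the listed polynomials are dense among those vanishing at $a,b$. Using (\ref{E:crude}) and homogeneity, we get
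\[
[p]_X\leq\tfrac72\|p\|_X\quad\text{whenever }p(a)=p(b)=0 .
\]

Now let $p$ be any matrix polynomial with $\|p\|_X\leq1$, and write
\[
p=\tfrac12\big(p(a)+p(b)\big)+z_1\big(p(a)-p(b)\big)+p_0 .
\]
Then $p_0$ vanishes at $a,b$ and $\|p_0\|_X\leq4$. So $[p]_X\leq1+2+14<18$, which proves statement 1.

For statement 2, write $p/18$ in the form (\ref{E:factor}) with all $\alpha_i$ contractive. Take $Q=D_1\oplus D_2\oplus D_3$ and
\[
\begin{pmatrix}A&B\\ C&0\end{pmatrix}=
\left(\begin{array}{ccc|c}0&\alpha_1&0&0\\0&0&\alpha_2&0\\0&0&0&\alpha_3\\ \hline \alpha_0&0&0&0\end{array}\right).
\]
This matrix is contractive, $(QA)^3=0$, and $C(I-QA)^{-1}QB=C(QA)^2QB=p/18$.

Finally, let $\Phi$ be a bounded homomorphism of $P(X)$, and apply it entrywise to (\ref{E:factor}). Each $D_i$ is diagonal, so its image has norm at most $\|\Phi\|$. The image of $p$ therefore has norm at most $18\|\Phi\|^3$. By density $\|\Phi\|_{cb}\leq18\|\Phi\|^3$. Statement 3 is the case $\Phi(q)=q(T)$.
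\end{proof}

\section{Further results}\label{S:further}

\begin{cor}
Let $X$ be as in Theorem~\ref{T:main}.
\begin{enumerate}
\item If a commuting pair $T$ satisfies (\ref{E:vn}), there is an invertible $S$ with $\|S\|\|S^{-1}\|\leq18c^3$ such that $S^{-1}TS$ has a commuting normal dilation with spectrum in $X$.
\item Every Banach algebra isomorphism of $P(X)$ onto an operator algebra is a complete isomorphism. In particular $MAXA(P(X))$ and $P(X)$ are completely boundedly isomorphic.
\end{enumerate}
\end{cor}

\begin{proof}
Paulsen's similarity theorem \cite[Chapter 9]{paulsen} says that a completely bounded unital homomorphism $\Phi$ is made completely contractive by a similarity with $\|S\|\|S^{-1}\|\leq\|\Phi\|_{cb}$. By Arveson's theorem \cite{arv}, a completely contractive unital homomorphism of $P(X)$ dilates to a $*$-representation of $C(X)$. This proves (1). In (2), the isomorphism is completely bounded by Theorem~\ref{T:main}. Its inverse is a bounded map into a commutative C*-algebra, so it is completely bounded as well.
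\end{proof}

Pisier's counterexample shows that two variables are needed.

\begin{prop}
If $Y\subset\C$ is compact and $P(Y)\neq C(Y)$, then $P(Y)$ fails the similarity property.
\end{prop}

\begin{proof}
By Lavrentiev's theorem $\widehat Y$ has interior. Let $\psi$ map $\D$ conformally onto a component $G$ of that interior. Let $T$ be Pisier's operator \cite{pisier-halmos}. The homomorphisms $q\mapsto(q\circ\psi)(rT)$, $0<r<1$, are uniformly bounded on $P(Y)$. Suppose their direct sum is completely bounded, with constant $c$.

The Farrell-Rubel-Shields theorem \cite[Chapter VI]{gamelin} gives polynomials $q_j$ with $\|q_j\|_Y\leq1$ which converge to $\psi^{-1}$ locally uniformly on $G$. For a matrix polynomial $p$, apply the complete bound to $p\circ q_j$ and let $j\to\infty$. We get $\|p(rT)\|\leq c\|p\|_{\overline\D}$. Letting $r\to1$ shows that $T$ is completely polynomially bounded, a contradiction.
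\end{proof}

Our set $X$ is a limit of curves. The construction does not decide the questions in \cite{jury} about the polydisk and ball algebras themselves, and it leaves the following open.

\begin{ques}
Can $P(X)$ have the similarity property if $X\subset\C^m$ has nonempty interior?
\end{ques}

\begin{ques}
Is there a proper uniform algebra on which $\|\Phi\|_{cb}\leq\|\Phi\|^3$ for all bounded unital homomorphisms $\Phi$?
\end{ques}

\end{document}
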